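\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0pt}{-3ex plus -1ex}{-2mm}{\normalfont\bfseries}}
\makeatother
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}\newcommand{\p}{\mathfrak p}
\newcommand{\U}{\mathsf U}\newcommand{\N}{\mathsf N}
\newcommand{\Wa}{\mathcal W}\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}\newcommand{\cV}{\mathcal V}
\newcommand{\bW}{\mathbf W}\newcommand{\alc}{\mathbf a}
\newcommand{\Gr}{\mathsf{Gr}}\newcommand{\Fl}{\mathsf{Fl}}
\newcommand{\la}{\lambda}
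\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\begin{center}
{\Large\bf Quantum groups at arbitrary roots of unity,\\[4pt]
Whittaker sheaves, and the loop Grassmannian}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
Let $\U_\zeta$ be Lusztig's quantum group of a simple Lie algebra at a complex root of unity $\zeta$. We prove that every block of finite dimensional $\U_\zeta$-modules is equivalent to a category of Whittaker perverse sheaves on a loop Grassmannian. There is no condition on $\zeta$: its order may be even, divisible by a bad prime, or smaller than the Coxeter number. Arkhipov, Bezrukavnikov and Ginzburg treated the principal block at odd orders above the Coxeter number. Their description by coherent sheaves on the Springer resolution now extends to every regular block. Lusztig's character formula follows for all roots of unity, and the abelian form of the Kazhdan--Lusztig equivalence follows for all negative rational levels.
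\end{abstract}

\centerline{\sf Table of Contents}
\begin{center}\footnotesize
\begin{tabular}{ll}
1.& Introduction\\
&{\bf I. Algebra}\\
2.& Restriction to the quantum Borel subalgebra\\
3.& Soergel bimodules and Wakimoto complexes\\
4.& The Whittaker functor\\
&{\bf II. Geometry}\\
5.& From bimodules to sheaves on the loop Grassmannian\\
6.& The equivalence theorem
\end{tabular}
\end{center}

\section{Introduction}

\subsection{The three categories.}
The subject of this paper is the diagram of equivalences
\begin{equation}\label{diagram}
D^b\Rep_\la(\U_\zeta)\ \xrightarrow[\ \text{all }\zeta,\ \text{all }\la\ ]{\sim}\ D^b\Perv_\la(\Gr)\ \xrightarrow[\ \la\text{ regular}\ ]{\sim}\ D^G_{\rm coherent}(\widetilde{\mathcal N}).
\end{equation}
Arkhipov, Bezrukavnikov and Ginzburg \cite{ABG} established it for the principal block, when $\zeta$ has odd order, greater than the Coxeter number $h$ and prime to $3$ in type $G_2$. We construct the first arrow with no hypothesis at all.

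Let $\g$ be a complex simple Lie algebra; the semisimple case follows by taking tensor products. Let $\alpha_1,\dots,\alpha_r$ be the simple roots, $Q\subset X$ the root and weight lattices, and $W$ the Weyl group, with longest element $w_0$ of length $n_0$. Normalize the invariant form so that $d_\beta=(\beta,\beta)/2$ equals $1$ for short roots, and put $\mathsf m=\max d_\beta$. Let $X^{++}$ be the set of \emph{strictly} dominant weights.

Fix any root of unity $\zeta\in\C$. Let $\Rep(\U_\zeta)$ be the category of finite dimensional modules of type $1$ over the quantum group with divided powers, that is, unital modules over Lusztig's modified form with weight lattice $X$. For $\mu\in X^{++}$ we write $V(\mu)$, $V^\vee(\mu)$, $L(\mu)$, $T(\mu)$ for the Weyl, dual Weyl, simple and indecomposable tilting modules of highest weight $\mu-\rho$.

Let $\ell$ be the order of $\zeta^2$ and $\ell_\beta$ the order of $\zeta^{2d_\beta}$. Let $\Wa$ be the group generated by the reflections $s_{\beta,n}$ in the hyperplanes $\langle\,\cdot\,,\beta^\vee\rangle=n$, for $n\in\ell_\beta\Z$. Thus $\Wa=W\ltimes Q_\zeta$ with $Q_\zeta=\bigoplus\Z\ell_{\alpha_i}\alpha_i$. Its fundamental alcove is
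\[
\alc=\{\mu\in X_{\mathbb R}: 0<\langle\mu,\beta^\vee\rangle<\ell_\beta\text{ for all }\beta>0\}.
\]
For $\la\in X\cap\overline\alc$, the \emph{block} $\Rep_\la(\U_\zeta)$ is the Serre subcategory generated by the $L(\mu)$ with $\mu\in\Wa\la\cap X^{++}$. It need not be indecomposable. It is \emph{regular} if $\la\in\alc$.

Let $G$ be the adjoint group with roots $\ell_\beta\beta$. Its Lie algebra is $\g$ if $\ell$ is prime to $\mathsf m$, and the Langlands dual of $\g$ otherwise. The dual group $G^\vee$ is simply connected and has affine Weyl group $\Wa$. We take $G^\vee$ over the algebraic closure of a finite field and use \'etale sheaves with coefficients in $\overline\Q_p\cong\C$. Let $\Gr$ be the loop Grassmannian of $G^\vee$ and $I$ the standard Iwahori subgroup.

A point $\la\in\overline\alc$ determines a parahoric subgroup containing $I$, whose Weyl group is the stabilizer $\Wa_\la$. In its reductive quotient, take the maximal unipotent subgroup opposite to the image of $I$, together with a nondegenerate additive character. Let $I_\la$ be the preimage of this subgroup. Then $\Perv_\la(\Gr)$ is the category of perverse sheaves that are $I_\la$-equivariant against the corresponding Artin--Schreier local system. It is a highest weight category whose simple objects are labelled by $\Wa\la\cap X^{++}$; see \S\ref{sheaves}. For $\la\in\alc$ it is the category of perverse sheaves smooth along the Schubert cells, as in \cite{ABG}.

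\begin{theorem}\label{main}
For every root of unity $\zeta$ there is an equivalence of abelian categories
\[
\Rep(\U_\zeta)\ \simeq\bigoplus_{\la\in X\cap\overline\alc}\Perv_\la(\Gr).
\]
It takes $V(\mu)$, $V^\vee(\mu)$, $L(\mu)$, $T(\mu)$ to the standard, costandard, simple and indecomposable tilting sheaves labelled by $\mu$. In particular, $\Rep_\la(\U_\zeta)\simeq\Perv_\la(\Gr)$.
\end{theorem}

\subsection{Consequences.}
Let $\widetilde{\mathcal N}$ be the Springer resolution for $G$, and let $D^G_{\rm coherent}(\widetilde{\mathcal N})$ be the triangulated category defined in \cite[\S3.2]{ABG}.

\begin{corollary}\label{springer}
For every regular block, the three categories in \eqref{diagram} are equivalent. Regular blocks exist exactly when $\ell\ge h$, if $\ell$ is prime to $\mathsf m$, and exactly when $\ell\ge\mathsf m h^\vee$ otherwise. Here $h^\vee$ is the dual Coxeter number.
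\end{corollary}

\begin{corollary}\label{characters}
{\sf(i)} Let $k$ be prime to $6$ and let $\zeta'^{\,2}$ have order $k\ell$. Then $\Rep_\la(\U_\zeta)\simeq\Rep_{k\la}(\U_{\zeta'})$, with $V(\mu)\mapsto V(k\mu)$ and $T(\mu)\mapsto T(k\mu)$.

{\sf(ii)} Lusztig's character formula holds for every $\zeta$. Namely, let $\mu=x\la\in X^{++}$, with $x\in\Wa$ as short as possible. Then
\[
\ch L(\mu)=\sum_{y\in\Wa,\ y\la\in X^{++}}(-1)^{\len(x)-\len(y)}P_{w_0y,\,w_0x}(1)\,\ch V(y\la),
\]
where the $P$ are the Kazhdan--Lusztig polynomials of $\Wa$.
\end{corollary}

By (i), Soergel's formula for tilting characters \cite{So1}, known for large $\ell$, also holds for every $\ell$.

For $\kappa\in\Q_{<0}$, let $\mathcal O_\kappa$ be the Kazhdan--Lusztig category of finite length, $\g[[z]]$-integrable modules over the affine Lie algebra at level $\kappa-h^\vee$.

\begin{corollary}\label{KLcor}
For every $\kappa\in\Q_{<0}$ and $\zeta=\exp(\pi\sqrt{-1}/\mathsf m\kappa)$, there is an equivalence of abelian categories $\mathcal O_\kappa\simeq\Rep(\U_\zeta)$ that matches the Weyl modules.
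\end{corollary}

We do not prove that this last equivalence is monoidal. Nor do we prove that Theorem \ref{main} intertwines tensoring by Frobenius pull-backs with Satake convolution, which \cite{ABG} prove for their functor. The coherent description is asserted only for regular blocks.

\subsection{Relation to earlier work.}
For large $\ell$, regular blocks can also be described by combining the equivalence of Kazhdan and Lusztig \cite{KL,L2} with the localization theorem of Kashiwara and Tanisaki \cite{KT} and the results of Fiebig \cite{F1}. The first of these is proved under a lower bound on $\ell$ in the exceptional and non-simply-laced types; see \cite{Ta}. Its extension by Chen and Fu \cite{CF} also restricts $\ell$. As far as we know, even the characters of the simple modules had not been determined for all $\zeta$. Only Corollary \ref{KLcor} and the remark on tilting characters use the Kazhdan--Lusztig equivalence.

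The closest work in method is Losev's \cite{Lo}. He describes category $\mathcal O$ of the mixed quantum group at odd roots of unity, by deforming over the affine Cartan subalgebra and passing to bimodules through Whittaker coinvariants. We take these ideas from him. Related results at odd order are due to Situ \cite{Si}, and to Vu \cite{Vu} for Harish-Chandra bimodules.

The correspondence between quantum Verma modules and Wakimoto objects was proposed by Gaitsgory \cite{Ga}. The twisted Whittaker character is Sevostyanov's \cite{Se}. Our treatment of lattices follows Soergel \cite{So2} and Fiebig \cite{F2}. Whittaker sheaves were proposed as a model for singular blocks of reductive groups in \cite{ACR,AR}.

\subsection{Outline of the proof.}
For small $\ell$ there is no regular weight, hence no wall-crossing functor, and the quantum Frobenius map behaves irregularly. We use neither. After deforming $\zeta$ to a formal parameter, we construct a chain of functors
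\[
\{\text{modules over the quantum Borel}\}\xrightarrow{\ \N\ }\{\text{lattices}\}\xrightarrow{\ \Theta\ }K^b(\text{Soergel bimodules})\xrightarrow{\ \Pi\ }D^b\Perv_\la(\Gr).
\]
We never need to know that $\N$ is fully faithful, or what its image is. It suffices to show that the composite kills a family of modules coming from $\mathfrak{sl}_2$, and this comes down to a computation with one bidiagonal matrix. Demazure modules then force the composite to carry Weyl and dual Weyl modules to standard and costandard sheaves. A functor with this property is automatically an equivalence on tilting objects.

\subsection{Plan of the paper.}
The reduction to $\mathfrak{sl}_2$ is in \S\ref{borel}. The functors $\Theta$, $\N$ and $\Pi$ are constructed in \S\ref{bimodules}, \S\ref{whittaker} and \S\ref{geometry}. They are combined in \S\ref{proofs}.

\bigskip
\centerline{\bf PART I: Algebra}

\section{Restriction to the quantum Borel subalgebra}\label{borel}

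\subsection{The deformed quantum group.}\label{deformed}
Put $A=\C[[\hbar]]$ and write $\zeta=e^\eta$. For $a\in\Q$ set $\zeta^a=e^{a\eta}$ and $q^a=\zeta^ae^{a\hbar}$, and put $q_i=q^{d_{\alpha_i}}$. Let $\U_A$ be Lusztig's form at $q$. We follow the conventions of \cite{L1}, writing $K_i$ for $\tilde K_i$. All modules in this section are $X$-graded and free of finite rank over $A$.

The generalized $q$-Schur algebras are split quasi-hereditary over $A$; see \cite[Ch.~29]{L1} and \cite{Do}. Their standard and costandard modules are the Weyl modules $V_A(\mu)$ and their duals $V^\vee_A(\mu)=V_A(-w_0\mu)^*$. The general theory \cite[\S4]{R2} gives the following facts, for any $\zeta$.
\begin{enumerate}
\item[(Q1)] $\Ext^j(V_A(\mu),V_A^\vee(\nu))$ is $A$ if $j=0$ and $\mu=\nu$, and is zero otherwise. Every module has a finite resolution by modules with Weyl filtrations.
\item[(Q2)] $T(\mu)$ lifts to a tilting module $T_A(\mu)$, and homomorphisms between tilting modules commute with reduction modulo $\hbar$. There are maps $V_A(\mu)\hookrightarrow T_A(\mu)\twoheadrightarrow V_A^\vee(\mu)$. The cokernel of the first is filtered by other Weyl modules, and the kernel of the second by other dual Weyl modules. Iterating gives finite tilting resolutions of $V_A(\mu)$ and $V_A^\vee(\mu)$.
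\end{enumerate}

\subsection{String modules.}
A \emph{Borel module} is a graded $\U_A^+$-module. The $K_i$ act through the grading, so tensor products and duals are defined. Let $A_\nu$ be the Borel module of rank one and weight $\nu$. The module $V\{\nu\}=V\otimes A_\nu$ is $V$ with its grading shifted, and $(V\{\nu\})^*\cong V^*\{-\nu\}$.

A Borel module is \emph{$i$-parabolic} if the action extends to the divided powers of $F_i$. This class is stable under duals, and under tensor products with $\U_A$-modules.

For $\nu\in X$ with $n=\langle\nu,\alpha_i^\vee\rangle\ge0$, the \emph{string module} $S_i(\nu)$ has a basis $v_0,\dots,v_n$, where $v_k$ has weight $\nu-k\alpha_i$ and
\[
E_i^{(a)}v_k=\begin{bmatrix}n-k+a\\ a\end{bmatrix}_{q_i}v_{k-a},\qquad E_j^{(a)}v_k=0\quad(j\ne i,\ a>0).
\]
It is the Weyl module for the Levi subalgebra attached to $i$. The formula shows that
\begin{equation}\label{behead}
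(S_i(\nu)/Av_0)\{\rho\}\cong S_i(\nu+\rho-\alpha_i)\qquad(n\ge1).
\end{equation}

\subsection{Functors that kill the string modules.}
Call an additive functor from Borel modules to a triangulated category \emph{exact} if it takes each short exact sequence to the first two arrows of a distinguished triangle. The next result plays the role of the Induction theorem of \cite{ABG}. Its mechanism goes back to Demazure's proof of Bott's theorem.

\begin{proposition}\label{induction}
Let $\Psi$ be an exact functor that kills all string modules. Then, for $\mu\in X^{++}$,
\[
\Psi(V_A(\mu)\{\rho\})\cong\Psi(A_\mu),\qquad \Psi(V^\vee_A(\mu)\{\rho\})\cong\Psi(A_{w_0\mu})[-n_0].
\]
\end{proposition}

\begin{proof}
\emph{Step 1: $\Psi$ kills all $i$-parabolic modules.} Choose a linear form that vanishes on $\alpha_i$ and is positive on the other simple roots. It filters an $i$-parabolic module, and the subquotients are direct sums of modules concentrated in one coset of $\Z\alpha_i$. By (Q1) for $\mathfrak{sl}_2$, each of these has a finite resolution by modules filtered by string modules.

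\emph{Step 2: Weyl modules.} Let $V=V_A(\mu)$, with canonical basis $\mathbf B$. By \cite[\S\S3.2--3.3]{Ka}, the Demazure submodules $V_w$, $w\in W$, are Borel submodules spanned by subsets $\mathbf B_w\subset\mathbf B$. Here $V_e$ is the highest weight line and $V_{w_0}=V$. If $s_iw>w$, then $V_{s_iw}$ is $i$-parabolic and $\mathbf B_{s_iw}$ is a union of $i$-strings of the crystal. The set $\mathbf B_w$ contains either the whole of such a string or only its top element.

Filter $V_{s_iw}$ as in Step 1, and refine by the length of the strings. By \cite[27.1.7--27.1.8]{L1}, the subquotients are direct sums of string modules whose bases $\{v_k\}$ are the $i$-strings. Hence $V_{s_iw}/V_w$ is filtered by modules $S_i(\nu)/Av_0$. By \eqref{behead}, the cokernel $Y$ of $A_\mu\to V\{\rho\}$ is filtered by string modules. This proves the first isomorphism.

The dual $Y^*$ is filtered by parabolic modules, so $\Psi$ kills it. Dualizing, and replacing $\mu$ by $-w_0\mu$, we obtain
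\begin{equation}\label{dualstep}
\Psi(V_A^\vee(\mu)\{-\rho\})\cong\Psi(A_{w_0\mu}).
\end{equation}

\emph{Step 3: dual Weyl modules.} By Step 1, the exact functor $\Psi'=\Psi(V_A^\vee(\mu)\otimes-)$ kills all string modules. We show by induction on $|\nu|$ that $\Psi'(A_\nu)=0$ whenever $|\nu|<|\rho|$.

Suppose that $\Psi'$ kills $A_{\nu'}$ for all $|\nu'|<|\nu|$, and that $\langle\nu,\alpha_i^\vee\rangle>0$. The weights of $S_i(\nu)$ other than $\nu$ and $s_i\nu$ are shorter than $\nu$. Therefore
\begin{equation}\label{reflect}
\Psi'(A_{s_i\nu})\cong\Psi'(A_\nu)[1].
\end{equation}
If $|\nu|<|\rho|$, the dominant conjugate $\nu^+$ of $\nu$ lies on a wall. Then $A_{\nu^+}$ is a string module, and \eqref{reflect} completes the induction.

Now \eqref{reflect} applies on the orbit $W\rho$ and gives $\Psi'(A_{-\rho})\cong\Psi'(A_\rho)[n_0]$. Together with \eqref{dualstep}, this is the second isomorphism.
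\end{proof}

\section{Soergel bimodules and Wakimoto complexes}\label{bimodules}

\subsection{Soergel bimodules.}
Let $\mathfrak V=X_\C\oplus\C\oplus\C$, with coordinates $(t,\hbar,c)$. The group $W$ acts on $t$, and $\gamma\in X$ acts by
\[
\tau_\gamma(t,\hbar,c)=\bigl(t+\hbar\gamma,\ \hbar,\ c+2(\gamma,t)+\hbar(\gamma,\gamma)\bigr).
\]
The resulting representation of $\Wa$ is the one on the Cartan subalgebra of the affine Kac--Moody algebra. The only nontrivial elements that fix a hyperplane pointwise are the $s_{\beta,n}$. The hyperplane of $s_{\beta,n}$ has equation $a_{\beta,n}:=\langle t,\beta^\vee\rangle-n\hbar=0$. Let $R$ be the ring of formal power series on $\mathfrak V$, and $\mathbb K$ its fraction field.

In this section $\la$ is any point of $\overline\alc$, and $R^\la$ is the ring of $\Wa_\la$-invariants. We fix a point $\la_0\in\alc$. For $\la=\la_0$ we identify $\Wa\la$ with $\Wa$ and drop the subscript $\la$. For $\mu=x\la$, let $R_\mu$ be the $(R,R^\la)$-bimodule $R$ on which $g\in R^\la$ acts on the right as $x(g)$. Let $\Res$ denote restriction of the right action from $R$ to $R^\la$, and put $\Ind=-\otimes_{R^\la}R$. These functors are biadjoint.

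For a reflection $\sigma$ put $B_\sigma=R\otimes_{R^\sigma}R$. Let $\cS$ be the category of summands of sums of tensor products of the $B_\sigma$, with $\sigma$ simple. Let $\cS_\la$ consist of the summands of their restrictions. We recall the following from \cite{So2,Wi}; the results are proved for graded bimodules and persist after completion.
\begin{itemize}
\item The bimodule $R\otimes_{R^\la}R$ lies in $\cS$.
\item Homomorphism spaces in $\cS_\la$ are free over $R$.
\item The indecomposable objects $B_\mu$ of $\cS_\la$ are labelled by $\Wa\la$. Over $\mathbb K$, the object $B_\mu$ involves $R_\mu$ once, and otherwise only $R_\nu$ with $\nu<\mu$ in the Bruhat order.
\item The duality $\Hom_R(-,R)$ fixes each $B_\mu$.
\end{itemize}

We write $*$ for the tensor product of complexes over $R$. For simple $\sigma$, the Rouquier complexes $\Delta_\sigma=[B_\sigma\to R]$ and $\nabla_\sigma=[R\to B_\sigma]$ have $B_\sigma$ in degree $0$ and cohomology $R_\sigma$. They are mutually inverse in $K^b(\cS)$ and satisfy the braid relations \cite{R1}. Reduced expressions thus define $\Delta_x$ and $\nabla_x$ for $x\in\Wa$.

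If $\sigma$ fixes $\la$, both maps above split over $R^\sigma$, so $\Res\Delta_\sigma\cong\Res R\cong\Res\nabla_\sigma$. Hence $\Delta_\mu=\Res\Delta_x$ and $\nabla_\mu=\Res\nabla_x$ depend only on $\mu=x\la$. They are exchanged by the duality.

\subsection{Lattices.}
A \emph{lattice} is an $(R,R^\la)$-bimodule $N$, finitely generated and torsion free over $R$, such that $\mathbb K\otimes_RN=\bigoplus_\mu N^\mu$ with $N^\mu$ a sum of copies of $\mathbb K\otimes R_\mu$. Its \emph{support} is the set of $\mu$ with $N^\mu\neq0$. A total order $\prec$ on $\Wa\la$ gives the filtration of $N$ by the submodules $N\cap\bigoplus_{\nu\preceq\mu}N^\nu$. We denote its subquotients by $\gr_\mu N$. Two distinct points are \emph{linked} if they differ by a reflection of $\Wa$.

\begin{lemma}\label{swap}
Suppose two total orders agree on linked pairs in the support of $N$. If all $\gr_\mu N$ are free over $R$ for one order, the same is true for the other. The two collections $\gr_\mu N$ are then functorially isomorphic.
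\end{lemma}

\begin{proof}
It suffices to transpose two neighbours $\mu=x\la$ and $\mu'=x'\la$ that are not linked. The subquotient $N'$ supported on $\{\mu,\mu'\}$ is free over $R$. The common zero locus of the functions $x(g)-x'(g)$, $g\in R^\la$, is the union of the fixed loci of the elements $x'wx^{-1}$, $w\in\Wa_\la$. It therefore has codimension at least $2$.

So for each prime $\p$ of height one there is $g$ with $x(g)-x'(g)\notin\p$, and the projections to $N'^{\mu}$ and $N'^{\mu'}$ preserve $N'_\p$. Since $N'=\bigcap_\p N'_\p$, they preserve $N'$, and $N'$ splits.
\end{proof}

We use two kinds of order. In a \emph{Bruhat type} order, the distance $|\mu-\la_0|$ increases weakly. Of two linked points, it puts first the one on the same side of their mirror as $\alc$. In a \emph{periodic} order, $(\mu,\rho)$ decreases weakly. Of two linked points, it puts first the one on the positive side of their mirror.

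Let $\cF_\la$, resp.\ $\cV_\la$, be the category of lattices with all $\gr_\mu$ free for a Bruhat type, resp.\ periodic, order. These are exact categories: a short exact sequence is \emph{admissible} if it stays exact after applying each $\gr_\mu$. Lemma \ref{swap} shows that the choice of order is immaterial. It also gives:
\begin{equation}\label{agree}
\text{on lattices supported in the antidominant chamber, $\cF_\la$ and $\cV_\la$ coincide as exact categories.}
\end{equation}

\subsection{Projective resolutions.}
The next lemma is essentially due to Soergel and Fiebig. We prove it in the form needed here.

\begin{lemma}\label{projective}
The objects of $\cS_\la$ lie in $\cF_\la$ and are projective there. The complex $\nabla_\mu$ is a projective resolution of $R_\mu$.
\end{lemma}

\begin{proof}
Order $\Wa$ so that the cosets $x\Wa_\la$ are intervals. Arrange the cosets by a Bruhat type order on $\Wa\la$, and each coset by length. This order agrees with the Bruhat order on linked pairs, so it computes $\gr_x$ on $\cF$. It follows that $\Res$ is an exact functor $\cF\to\cF_\la$.

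Suppose that $R\otimes_{R^\la}R\in\cF$, and let $x$ be shortest in its coset. Then $\Ind R_{x\la}=R_x\otimes_R(R\otimes_{R^\la}R)$ lies in $\cF$, since $w\mapsto xw$ preserves the order on $\Wa_\la$. For $N\in\cF_\la$ and $w\in\Wa_\la$ we have
\[
\gr_{xw}\Ind N=\gr_{x\la}N\otimes_R\gr_{xw}\Ind R_{x\la}.
\]
So $\Ind$ is an exact functor $\cF_\la\to\cF$.

The supposition holds when $\Wa_\la=\{e,\sigma\}$, by the sequence $0\to R\to B_\sigma\to R_\sigma\to0$. Thus $-\otimes_RB_\sigma$ is exact on $\cF$, and $\cS\subset\cF$. The supposition therefore holds for every $\la$.

By adjunction,
\[
\Hom\bigl(\Res(B_{\sigma_1}\otimes\dots\otimes B_{\sigma_n}),N\bigr)=\Hom\bigl(R,\ \Ind N\otimes B_{\sigma_n}\otimes\dots\otimes B_{\sigma_1}\bigr).
\]
On $\cF$ we have $\Hom(R,-)=\gr_e$, because $e$ comes first. This functor is exact, which proves projectivity.

Finally, if $x\sigma>x$, the sequence $0\to R_x\to R_x\otimes B_\sigma\to R_{x\sigma}\to0$ is admissible. By induction on length, $\nabla_x$ resolves $R_x$. Now apply $\Res$.
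\end{proof}

By the horseshoe lemma, every object of $\cF_\la$ has a finite resolution by objects of $\cS_\la$. This defines a fully faithful functor $\cF_\la\to K^b(\cS_\la)$, with left inverse $H^0$, that takes admissible sequences to distinguished triangles.

A bounded complex in degrees $\le0$ is such a resolution exactly when each of its $\gr_\mu$ has cohomology only in degree $0$, and that cohomology is free. This property passes to extensions. So, for any subset $\Sigma\subset\Wa\la$,
\begin{equation}\label{resolve}
H^0:\{\text{iterated extensions of the }\nabla_\mu,\ \mu\in\Sigma\}\ \xrightarrow{\ \sim\ }\ \{N\in\cF_\la\text{ supported in }\Sigma\}.
\end{equation}

\subsection{Wakimoto complexes.}
The following complexes imitate Mirkovi\'c's Wakimoto sheaves \cite[\S8]{ABG}. Choose a gallery of alcoves from $\alc$ to $x\alc$. To a step $y\alc\to y\sigma\alc$ attach $\Delta_\sigma$ if it goes \emph{up}, that is, to the positive side of the wall. Attach $\nabla_\sigma$ if it goes down. Let $\bW_x$ be the product of these complexes.

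Let $\tau\in\Wa$ be a translation that moves the whole gallery into the antidominant chamber. There a step goes down exactly when it increases the length. So the product is $\nabla_\tau^{-1}*\nabla_{\tau x}$, and $\bW_x$ does not depend on the gallery.

Put $\bW_\mu=\Res\bW_x$ for $\mu=x\la$; this depends only on $\mu$. Its cohomology is $R_\mu$, in degree $0$. Concatenating galleries gives $\bW_\tau*\bW_\mu=\bW_{\tau\mu}$ for every translation $\tau\in\Wa$. Taking minimal galleries gives
\begin{equation}\label{chambers}
\bW_\mu=\Delta_\mu\ \text{ for dominant }\mu,\qquad \bW_\mu=\nabla_\mu\ \text{ for antidominant }\mu.
\end{equation}
Let $\cV'_\la\subset K^b(\cS_\la)$ be the full subcategory of iterated extensions of the $\bW_\mu$.

\begin{proposition}\label{lift}
The functor $H^0:\cV'_\la\to\cV_\la$ is an equivalence. Its inverse $\Theta$ is $R$-linear, sends $R_\mu$ to $\bW_\mu$, and takes admissible sequences to distinguished triangles.
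\end{proposition}

\begin{proof}
For a translation $\tau$, the functors $\bW_\tau*-$ and $R_\tau\otimes_R-$ are autoequivalences of $\cV'_\la$ and $\cV_\la$. They preserve triangles and admissible sequences, and $H^0$ intertwines them. Each assertion involves only finitely many points of $\Wa\la$ at a time, so we may translate these points into the antidominant chamber. There the assertion follows from \eqref{agree}, \eqref{resolve} and \eqref{chambers}.
\end{proof}

\subsection{Dihedral lattices.}\label{dihedral}
For a finite set $\Sigma\subset\Wa\la$, define the lattice
\[
Z(\Sigma)=\Bigl\{(r_\mu)\in\bigoplus_{\mu\in\Sigma}R_\mu:\ r_\mu\equiv r_{\mu'}\bmod a_{\beta,n}\ \text{ whenever }\mu'=s_{\beta,n}\mu,\ n\in\ell_\beta\Z\Bigr\}.
\]
It is the intersection of its localizations at the primes of height one.

Fix a simple root $\alpha=\alpha_i$. Let $\mathcal D\subset\Wa$ be the infinite dihedral group generated by $s=s_{\alpha,0}$ and $s'=s_{\alpha,\ell_\alpha}$. An \emph{$i$-segment} is a nonempty set of the form $\{\mu\in\mathcal D\mu_0:|\langle\mu,\alpha^\vee\rangle|\le n\}$.

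\begin{proposition}\label{segment}
If $\Sigma\subset\Wa\la$ is an $i$-segment, then $Z(\Sigma)\in\cV_\la$. Moreover, $\Theta Z(\Sigma)$ is a direct summand of $B_s*\mathbf X$ for some $\mathbf X\in K^b(\cS_\la)$.
\end{proposition}

\begin{proof}
Consider the alcoves $y\alc$ in the strip $0<\langle\,\cdot\,,\alpha^\vee\rangle<\ell_\alpha$. Call an $R$-bimodule $D$ \emph{good at $y$} if $D\otimes R_y=H^0(\mathbf Y)$ for some complex $\mathbf Y=B_s*\mathbf X$ that is an iterated extension of the $\bW_{uy}$, $u\in\mathcal D$. For example, $B_s$ is good at $e$.

Suppose that $D$ is good at $y$, and that the adjacent alcove $y\sigma\alc$ also lies in the strip. Their common wall belongs to a positive root $\beta\ne\alpha$, and $s\beta$ is again positive. So the steps $uy\alc\to uy\sigma\alc$, for $u\in\mathcal D$, all go up or all go down. Multiplying $\mathbf Y$ on the right by $\Delta_\sigma$ or $\nabla_\sigma$ accordingly shows that $D$ is good at $y\sigma$. The strip is convex, so $D$ is good at all of its alcoves.

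Next let $u_0\in\{s,s'\}$, and choose $y$ in the strip with $u_0y=y\sigma$ for a simple $\sigma$. The complex $\bW_{uy}*B_\sigma$ is an extension of $\bW_{uy}$ and $\bW_{uu_0y}$, in one order or the other. Also $R_y\otimes B_\sigma\cong B_{u_0}\otimes R_y$. So the complex $\mathbf Y*B_\sigma$ shows that $D\otimes B_{u_0}$ is good. Thus every alternating product $D_k=B_s\otimes B_{s'}\otimes B_s\otimes\cdots$ with $k\ge1$ factors is good.

Choose the base point $\mu_0$ of $\Sigma$ in the closed strip, and write $\mu_0=y\la$ with $y\alc$ in the strip. The set $\widetilde\Sigma=\{u\in\mathcal D:u\mu_0\in\Sigma\}$ corresponds to an $s$-stable family of consecutive strips. It is therefore the Bruhat interval of $\mathcal D$ below an alternating product $ss's\cdots$, say of length $k$.

By Soergel's analysis of dihedral groups \cite[\S4]{So2}, the image of $R\otimes_\C R$ in $\bigoplus_{u\in\widetilde\Sigma}R_u$ is a direct summand of $D_k$. This image is thus free, and it agrees with $Z(\widetilde\Sigma)$ at every prime of height one. So it equals $Z(\widetilde\Sigma)$.

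If $\mu_0$ lies in the open strip, then $\Res(Z(\widetilde\Sigma)\otimes R_y)=Z(\Sigma)$. Otherwise $\mu_0$ is fixed by some $u_0\in\{s,s'\}$. In that case $(r_u)\mapsto(r_{uu_0})$ is an involution of this bimodule, with invariants $Z(\Sigma)$. In both cases $Z(\Sigma)$ is a direct summand of $H^0(\Res\mathbf Y)$, where $\Res\mathbf Y=B_s*\Res\mathbf X$ lies in $\cV'_\la$. Now apply Proposition \ref{lift}.
\end{proof}

\section{The Whittaker functor}\label{whittaker}

\subsection{Statement.}
This section is devoted to the following result.

\begin{theorem}\label{functorN}
There is an $A$-linear functor $\N=\bigoplus\N_\la$ from Borel modules to $\bigoplus_{\la\in X\cap\overline\alc}\cV_\la$ with the following properties.

{\sf(i)} $\gr_\mu\N(V)=V_\mu\otimes_AR$, functorially in $V$. In particular, $\N(A_\mu)=R_\mu$, and $\N$ takes short exact sequences to admissible ones.

{\sf(ii)} $\N(S_i(\nu))$ is a direct sum of lattices $Z(\Sigma)$ attached to $i$-segments.
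\end{theorem}

As a left $R$-module, $\N(V)$ will be $V\otimes_AR$. The right action will come from central operators.

\subsection{The Casimir operator on Whittaker coinvariants.}
Put $R'=R[\hbar^{-1}]$. Let $\U'$ be the quantum group over the field $A[\hbar^{-1}]$, with Cartan part spanned by the $K_\nu$, $\nu\in X$. In this field $q$ is not a root of unity. Let $K_\nu$ act on $V_\mu\otimes_AR'$ by $q^{(\nu,\mu-\rho)}e^{-(\nu,t)}$. Inducing to $\U'$ gives an $X$-graded module
\[
M=\U'^-\otimes(V\otimes_AR').
\]

Let $\mathbf f$ be Lusztig's algebra, with generators $\theta_i$, bilinear form $(\ ,\ )$, and embeddings $x\mapsto x^\pm$ in $\U'$. For $\beta=\sum a_i\alpha_i$ with all $a_i\ge0$, put $\theta_\beta=\theta_1^{(a_1)}\cdots\theta_r^{(a_r)}$. The definition of the form and \cite[1.4.4]{L1} give, for a monomial of degree $\beta$,
\begin{equation}\label{pairing}
(\theta_\beta,\theta_{i_1}\cdots\theta_{i_n})=q^{\,\rm inv}\prod_i\frac{q_i^{a_i(a_i+1)/2}}{(q_i-q_i^{-1})^{a_i}},\qquad {\rm inv}=\sum_{k<l,\ i_k>i_l}(\alpha_{i_k},\alpha_{i_l}).
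\end{equation}
Let $\epsilon$ be the bilinear form on $X_\Q$ with $\epsilon(\alpha_i,\alpha_j)=-(\alpha_i,\alpha_j)$ for $i>j$, and $\epsilon(\alpha_i,\alpha_j)=0$ for $i\le j$. Put
\[
\gamma_i(\mu)=\frac{q^{\epsilon(\alpha_i,\mu)}}{q_i-q_i^{-1}},\qquad
\chi_\mu(\theta_{i_1}\cdots\theta_{i_n})=\prod_{k=1}^n\gamma_{i_k}(\mu-\alpha_{i_{k+1}}-\dots-\alpha_{i_n}).
\]
By \eqref{pairing}, in degree $\beta$ the function $\chi_\mu$ is a power of $q$ times $(\theta_\beta,-)$. In particular, it is a well defined linear form on $\mathbf f$.

Define $\mathsf w:M\to V\otimes_AR'$ by $\mathsf w(x^-\otimes v)=\chi_\mu(x)v$ for $v\in V_\mu$. Its kernel is spanned over $R'$ by the elements $F_im-\gamma_i(\deg m)m$, with $m$ homogeneous. Consequently, any $R'$-linear endomorphism of $M$ of degree $0$ that commutes with the $F_i$ descends to $V\otimes_AR'$.

Consider the quantum Casimir operator \cite[\S6.1]{L1}. It has the form
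\[
\Omega_0=\sum_\beta q^{n_\beta}\sum_b\bar b^{\,-}K_\beta\,(b^*)^+ .
\]
Here $b$ and $b^*$ run over dual bases of $\mathbf f_\beta$, the $n_\beta$ are integers, the term with $\beta=0$ is $1$, and $b\mapsto\bar b$ denotes the anti-automorphism fixing the $\theta_i$, which preserves the form. The operator satisfies $\Omega_0F_i=F_iK_i\Omega_0K_i$. Put
\[
\omega_\mu=q^{(\mu,\mu)}e^{-2(\mu,t)},
\]
and let $\Omega$ act on $M$ in degree $\mu$ as $\omega_\mu\Omega_0$. The ratio $\omega_\mu/\omega_{\mu-\alpha_i}$ is the eigenvalue of $K_i^2$ in degree $\mu$. Hence $\Omega$ commutes with the $F_i$, and it descends.

Since $\sum_b(\theta_\beta,\bar b)\,b^*=\bar\theta_\beta$, the descended operator is given by
\begin{equation}\label{omega}
\Omega v=\omega_\mu\sum_\beta u_{\beta,\mu}\,E_r^{(a_r)}\cdots E_1^{(a_1)}v\qquad(v\in V_\mu).
\end{equation}
The $u_{\beta,\mu}$ are units of $R$ that do not depend on $V$, and $u_{0,\mu}=1$. Thus \emph{$\Omega$ preserves $\N:=V\otimes_AR$}. This is the only integrality statement that we need.

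The operator $\Omega$ is triangular, and the $\omega_\mu$ are pairwise distinct even modulo $\hbar$. So $\mathbb K\otimes\N$ is the direct sum of the eigenspaces $\N^\mu$. The projections to them preserve the localization $\N_{(\hbar)}$. By triangularity, for a periodic order, the filtration defined by the $\N^\mu$ is the filtration by weights of $V$. This gives the formula in (i).

\subsection{The bimodule structure.}
Let $\mathcal Z$ be the algebra of tuples $(r_\mu)$ of elements of $R$, indexed by the weights of $V$, whose action on $\bigoplus\N^\mu$ preserves $\N$. It is a finite $R$-algebra. It contains $(\omega_\mu)$ and the idempotents of the cosets of $Q$.

Let $z_\mu$ be the point $\nu\mapsto\zeta^{2(\nu,\mu)}$ of the torus $\Hom(X,\C^\times)$, and let $\exp(t)$ be the formal point $\nu\mapsto e^{(\nu,t)}$. Let $f\in\C[X]^W$. The Harish-Chandra isomorphism for generic $q$ \cite[\S7.1]{Jo} provides a central element of $\U'$ that acts on highest weight vectors of degree $\mu$ by
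\[
f_\mu=f\bigl(z_\mu\exp(-2(t-\hbar\mu))\bigr).
\]
This element descends to $\N[\hbar^{-1}]$ and commutes with $\Omega$, so it acts on $\N^\mu$ by $f_\mu$. It therefore also preserves $\N_{(\hbar)}$. Since $\N=\N[\hbar^{-1}]\cap\N_{(\hbar)}$, we get $(f_\mu)\in\mathcal Z$.

For $\gamma\in Q$ we have $z_\gamma=1$ if and only if $\gamma\in Q_\zeta$, as one sees by evaluating on the fundamental weights. So the tuples $(f_\mu)$, taken modulo the maximal ideal, separate the $\Wa$-orbits within a coset of $Q$. As $R$ is complete, $\mathcal Z$ contains the idempotents of the $\Wa$-orbits. This gives the decomposition $\N=\bigoplus\N_\la$.

It remains to show that, for $g\in R^\la$, the operator acting on $\N^{x\la}$ by $x(g)$ preserves $\N_\la$. The elements $g$ with this property form a closed subalgebra containing $\hbar$.

The group $W'=\tau_{-\la}\Wa_\la\tau_\la$ is the stabilizer of $z_\la$ in $W$. The elements of $R^\la$ are the functions $g=g_0\circ\tau_{-\la}$ with $g_0\in R^{W'}$. For $x=\tau_\gamma w$ and $\mu=x\la$ we have $\tau_{-\la}x^{-1}=w^{-1}\tau_{-\mu}$, so
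\[
x(g)=g_0\circ w^{-1}\circ\tau_{-\mu}.
\]
The ring $R^{W'}$ is topologically generated by $\hbar$, $c$ and the functions $f(z_\la\exp(-2t))$, $f\in\C[X]^W$. Indeed, the completion of $\C[X]^W$ at the image of $z_\la$ is the ring of $W'$-invariants in the completed local ring of $z_\la$. We check the last two kinds of generator.

For $g_0=f(z_\la\exp(-2t))$ we get $x(g)=f_\mu$, because $z_\mu=wz_\la$. For $g_0=c$ we get
\[
x(g)=c-2(\mu,t)+\hbar(\mu,\mu)=c+\log\bigl(\omega_\mu/\zeta^{(\mu,\mu)}\bigr).
\]
Now $|s_{\beta,n}\mu|^2-|\mu|^2=2d_\beta n(n-\langle\mu,\beta^\vee\rangle)$, so $\zeta^{(\mu,\mu)}$ is constant on $\Wa\la$. Hence this operator preserves $\N_\la$ as well.

Thus $\N_\la(V)$ is a lattice in $\cV_\la$. By \eqref{omega}, morphisms of Borel modules commute with $\Omega$, so they induce maps of bimodules. This proves Theorem \ref{functorN}(i).

\subsection{The rank one computation.}
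Let $V=S_i(\nu)$. Write $\alpha=\alpha_i$, $n=\langle\nu,\alpha^\vee\rangle$, $\mu_k=\nu-k\alpha$, $\xi=e^{-(\alpha,t)}$ and $\{j\}=q_i^j-q_i^{-j}$.

The $E_j$ with $j\ne i$ kill the subspace $M_i=\sum_aF_i^a\otimes V\otimes R'$ of $M$. On this subspace, $\Omega$ involves only the terms with $\beta\in\Z\alpha$. So the operator
\[
C=\{1\}^2F_iE_i+q_iK_i+q_i^{-1}K_i^{-1}
\]
commutes on $M_i$ with $F_i$ and $\Omega$. The kernel of $\mathsf w$ on $M_i$ is spanned by the elements $F_im-\gamma_i(\deg m)m$. Hence $C$ descends to $\N[\hbar^{-1}]$, where
\[
Cv_k=C_kv_k+b_kv_{k-1},\qquad C_k=q_i^{n-2k}\xi+q_i^{2k-n}\xi^{-1},\qquad b_k=(\text{a power of }q)\cdot\{n-k+1\}.
\]
It acts on the line $\N^{\mu_k}$ by $C_k$. We have
\[
C_k-C_l=\{l-k\}\,p_{kl},\qquad p_{kl}=q_i^{m}\xi-q_i^{-m}\xi^{-1},\qquad m=n-k-l.
\]
If $m\notin\ell_\alpha\Z$, then $p_{kl}$ is a unit of $R$. If $m\in\ell_\alpha\Z$, then $p_{kl}$ is a unit times $a_{\alpha,m}$, and $\mu_l=s_{\alpha,m}\mu_k$.

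Let $e_k\in\N^{\mu_k}$ be the component of $v_n$. Use the basis $e_0,\dots,e_n$ to identify $\mathbb K\otimes\N$ with $\mathbb K^{n+1}$. The weights $\mu_k$ split into $i$-segments; let $Z\subset R^{n+1}$ be the direct sum of their lattices $Z(\Sigma)$. We claim that $\N=Z$. It is enough to check this at each prime $\p$ of height one.

\emph{Case $\p\neq(\hbar)$.} The $b_k$ are units in $R_\p$, so $v_n$ is a cyclic vector for $C$. Thus $\N_\p$ is the subalgebra of $R_\p^{n+1}$ generated by $(C_0,\dots,C_n)$. For $k\neq l$, the difference $C_k-C_l$ is a unit unless $\p=(a_{\alpha,m})$ with $m=n-k-l\in\ell_\alpha\Z$. In that case it is a uniformizer. Since $\p$ determines $m$, the exceptional pairs $\{k,l\}$ are disjoint. Therefore $\N_\p=Z_\p$.

\emph{Case $\p=(\hbar)$.} Here $Z_\p=R_\p^{n+1}$, and $\N_\p$ is the direct sum of its intersections with the $\N^{\mu_k}$. The $k$-th intersection maps isomorphically onto $R_\p$ by taking the coefficient of $v_k$. As $C$ is bidiagonal, this coefficient in $e_k$ is
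\[
\prod_{l=k+1}^n\frac{b_l}{C_k-C_l}=(\text{a power of }q)\cdot\prod_{l=k+1}^n p_{kl}^{-1},
\]
because the factors $\{1\},\dots,\{n-k\}$ cancel. This is a unit in $R_\p$, so again $\N_\p=Z_\p$.

The proof of Theorem \ref{functorN} is complete.\qed

\bigskip
\centerline{\bf PART II: Geometry}

\section{From bimodules to sheaves on the loop Grassmannian}\label{geometry}

\subsection{Whittaker sheaves.}\label{sheaves}
Let $\Fl$ be the affine flag variety of $G^\vee$ and $\pi:\Fl\to\Gr$ the projection. Define $\Perv_\la(\Fl)$ in the same way as $\Perv_\la(\Gr)$. We recall the basic facts from \cite[\S4.4]{BY} and \cite[\S3]{AR}.

The $I_\la$-orbits on $\Fl$ that carry a nonzero equivariant local system are labelled by $\Wa\la$. The point $\mu=x\la$, with $x$ shortest, corresponds to the orbit of $x^{-1}$, and the closure order is the Bruhat order. The corresponding orbits on $\Gr$ are the images of those with $\mu\in X^{++}$.

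Both categories are highest weight categories. We denote their standard, costandard and indecomposable tilting objects by $\Delta_\mu^\Fl,\nabla_\mu^\Fl,\mathcal T_\mu^\Fl$ and $\Delta_\mu^\Gr,\nabla_\mu^\Gr,\mathcal T_\mu^\Gr$. In both cases, the equivariant derived category is the bounded derived category of the heart, by the argument of \cite[\S3.3]{BGS}. It is therefore also the bounded homotopy category of tilting objects.

For $\mu\in\Wa\la\cap X^{++}$ and $w\in W$, the orbit of $w\mu$ is fibred over the orbit of $\mu$ in $\Gr$, with affine spaces of dimension $\len(w)$ as fibres. Hence
\begin{equation}\label{push}
\pi_*\Delta^\Fl_{w\mu}=\Delta^\Gr_\mu[-\len(w)],\qquad \pi_*\nabla^\Fl_{w\mu}=\nabla^\Gr_\mu[\len(w)].
\end{equation}
If $\nu$ is fixed by a reflection of $W$, then $\pi_*\Delta^\Fl_\nu=\pi_*\nabla^\Fl_\nu=0$, since the image orbit carries no nonzero equivariant sheaf.

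\subsection{The functor $\Pi$.}
We use the following theorem of Bezrukavnikov and Yun.

\begin{theorem}[\cite{BY}]\label{BYthm}
There is a $\C$-linear functor $\Pi_0$ from $\cS_\la$ to the tilting objects of $\Perv_\la(\Fl)$. It sends $B_\mu$ to $\mathcal T^\Fl_\mu$ and induces isomorphisms
\[
\C\otimes_R\Hom(B,B')\xrightarrow{\ \sim\ }\Hom(\Pi_0B,\Pi_0B').
\]
\end{theorem}

This is the duality of \cite[Theorem 5.5.1]{BY} for the affine Kac--Moody group of $G^\vee$, restricted to semisimple complexes, with the Frobenius structure forgotten. The Ext-algebra of those complexes is expressed through Soergel bimodules by \cite[Proposition 3.1.6]{BY} and adjunction. No quantum group enters.

Extend $\Pi_0$ to complexes, and put $\Pi=\pi_*\Pi_0:K^b(\cS_\la)\to D^b\Perv_\la(\Gr)$. By construction, $\Pi(\hbar f)=0$ for every morphism $f$.

\begin{proposition}\label{Pi}
{\sf(i)} For $\mu\in\Wa\la\cap X^{++}$ we have $\Pi\bW_\mu\cong\Delta^\Gr_\mu$ and $\Pi\bW_{w_0\mu}\cong\nabla^\Gr_\mu[n_0]$.

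{\sf(ii)} For a simple reflection $s$ of $W$ and any $\mathbf X\in K^b(\cS_\la)$, we have $\Pi(B_s*\mathbf X)=0$.
\end{proposition}

\begin{proof}
(i) Let $\mu\in\Wa\la$ be arbitrary, and compute $\nabla_\mu$ from the shortest $x$ with $x\la=\mu$. This complex contains $B_\mu$ once, in degree $0$, and otherwise only $B_\nu$ with $\nu<\mu$.

For $\nu<\mu$, Lemma \ref{projective} shows that $\Hom^\bullet(B_\nu,\nabla_\mu)$ is quasi-isomorphic to $\Hom(B_\nu,R_\mu)=0$. It is a bounded complex of free $R$-modules, so it remains acyclic after applying $\C\otimes_R-$.

Thus $\Pi_0\nabla_\mu$ is supported on the closure of the orbit of $\mu$, and agrees with $\nabla^\Fl_\mu$ on that orbit. It is also right orthogonal to every object supported on the boundary. So $\Pi_0\nabla_\mu\cong\nabla^\Fl_\mu$. The dual argument gives $\Pi_0\Delta_\mu\cong\Delta^\Fl_\mu$. Now use \eqref{chambers} and \eqref{push}.

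(ii) The argument is that of \cite{Yu}. We may assume that $\mathbf X\in\cS_\la$. Put $B=B_s\otimes\mathbf X$ and $\mathcal Y=\Pi B$. The ranks of $\gr_\nu B$ and $\gr_{s\nu}B$ are equal, and the class of $B$ is $\sum_\nu\operatorname{rk}(\gr_\nu B)[\nabla_\nu]$. By \eqref{push}, the class of $\mathcal Y$ in the Grothendieck group is zero.

Since $\Pi_0B$ is tilting, $\mathcal Y$ is an iterated extension of objects $\Delta^\Gr_\nu[-j]$ with $j\ge0$. It is also an iterated extension of objects $\nabla^\Gr_\nu[j]$ with $j\ge0$. If $\mathcal Y\neq0$, its restriction to an orbit open in its support is therefore concentrated in perverse degree $0$. Its class is then nonzero, a contradiction.
\end{proof}

\section{The equivalence theorem}\label{proofs}

\subsection{Proof of Theorem \ref{main}.}
Put $\mathcal P=\bigoplus_\la\Perv_\la(\Gr)$. For a Borel module $V$, define
\[
\Psi(V)=\bigoplus_\la\Pi\,\Theta\,\N_\la(V)\in D^b\mathcal P .
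\]
By Theorem \ref{functorN}(i) and Proposition \ref{lift}, the functor $\Psi$ is exact, and $\Psi(A_\mu)=\Pi\bW_\mu$. It kills the string modules, by Theorem \ref{functorN}(ii), Proposition \ref{segment} and Proposition \ref{Pi}(ii).

For a $\U_A$-module $V$ put $\Upsilon(V)=\Psi(V\{\rho\})$. Propositions \ref{induction} and \ref{Pi}(i) give
\begin{equation}\label{standards}
\Upsilon V_A(\mu)\cong\Delta^\Gr_\mu,\qquad \Upsilon V^\vee_A(\mu)\cong\nabla^\Gr_\mu .
\end{equation}
So $\Upsilon$ is an exact functor from modules with Weyl filtrations to perverse sheaves with standard filtrations, and likewise for the dual filtrations. In particular, it takes tilting modules to tilting sheaves.

\emph{Full faithfulness.} Let $V$ have a Weyl filtration and $V'$ a dual Weyl filtration. We claim that
\begin{equation}\label{ff}
\C\otimes_A\Hom(V,V')\longrightarrow\Hom(\Upsilon V,\Upsilon V')
\end{equation}
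is bijective. The map is defined because $\Upsilon(\hbar f)=0$. Both sides are exact in $V$ and in $V'$, by (Q1) and its analogue in $\mathcal P$. So we may take $V=V_A(\mu)$ and $V'=V_A^\vee(\nu)$. Both sides then have dimension $\delta_{\mu\nu}$. It remains to see that $\Upsilon$ does not kill the composite $V_A(\mu)\to T_A(\mu)\to V_A^\vee(\mu)$ of (Q2).

Applying $\Upsilon$ gives maps of perverse sheaves
\begin{equation}\label{through}
\Delta^\Gr_\mu\hookrightarrow\Upsilon T_A(\mu)\twoheadrightarrow\nabla^\Gr_\mu .
\end{equation}
The cokernel of the first map is filtered by $\Delta^\Gr_\nu$ with $\nu\ne\mu$, so it admits no nonzero map to $\nabla_\mu^\Gr$. Hence the composite is nonzero, and the claim follows. By (Q2), $\Upsilon$ induces a fully faithful functor from the tilting $\U_\zeta$-modules to the tilting objects of $\mathcal P$.

\emph{Essential surjectivity.} The two maps in \eqref{through} extend and lift to maps $\mathcal T^\Gr_\mu\to\Upsilon T_A(\mu)\to\mathcal T^\Gr_\mu$. Their composite is nonzero on the orbit of $\mu$, so it is an automorphism. By full faithfulness, $\Upsilon T_A(\mu)$ is indecomposable. It is therefore isomorphic to $\mathcal T^\Gr_\mu$, and the two categories of tilting objects are equivalent.

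\emph{The abelian categories.} Passing to bounded homotopy categories gives an equivalence $D^b\Rep(\U_\zeta)\simeq D^b\mathcal P$. The tilting resolution of $V_A(\mu)$ in (Q2) reduces modulo $\hbar$ to a resolution of $V(\mu)$. By \eqref{standards}, $\Upsilon$ takes it to a resolution of $\Delta^\Gr_\mu$. So the equivalence sends $V(\mu)$ to $\Delta^\Gr_\mu$, and in the same way it sends $V^\vee(\mu)$ to $\nabla^\Gr_\mu$.

In the derived category of a highest weight category, an object $Y$ lies in the heart exactly when
\[
\Hom(\Delta,Y[j])=\Hom(Y,\nabla[j])=0
\]
for all $j<0$, all standard $\Delta$ and all costandard $\nabla$. Hence the equivalence identifies the hearts. The simple objects correspond because they are the heads of the standard ones.\qed

\subsection{Proofs of the corollaries.}

\begin{proof}[Proof of Corollary \ref{springer}]
For $\la\in\alc$, combine Theorem \ref{main} with the equivalence $D^b\Perv(\Gr)\simeq D^G_{\rm coherent}(\widetilde{\mathcal N})$ of \cite[Theorem 9.1.4]{ABG}, which involves no root of unity.

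The alcove $\alc$ contains a weight if and only if it contains $\rho$. If $\ell$ is prime to $\mathsf m$, this means $h-1<\ell$. Otherwise it means $h^\vee-1<\ell/\mathsf m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{characters}]
(i) Passing from $\zeta$ to $\zeta'$ multiplies every $\ell_\beta$ by $k$. It changes neither $G$ nor the parahoric subgroup, so Theorem \ref{main} identifies both blocks with the same category of sheaves.

(ii) For $\la\in\alc$, this is the Kazhdan--Lusztig formula for the class of an intersection cohomology sheaf on $\Gr$. For general $\la$, apply the Whittaker averaging functor $\Perv_{\la_0}(\Gr)\to\Perv_\la(\Gr)$; see \cite[\S3]{AR}. This functor is exact. It sends the standard object labelled by $y$ to $\Delta^\Gr_{y\la}$ if $y\la\in X^{++}$, and to zero otherwise. For $x$ as in the statement, it sends the simple object labelled by $x$ to the simple object labelled by $x\la$.
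\end{proof}

\begin{proof}[Proof of Corollary \ref{KLcor}]
At level $\kappa-h^\vee$, the real root $\beta+n\delta$ is integral exactly when $n\mathsf m\kappa/d_\beta\in\Z$. It follows that the integral Weyl group acts on the $\rho$-shifted highest weights as $\Wa$. Thus $\mathcal O_\kappa$ is a direct sum over $\la\in X\cap\overline\alc$. Its $\la$-summand is the Serre subcategory, cut out by the condition $\mu\in X^{++}$, of a block of the affine category $\mathcal O$; compare \cite{So1}.

Fiebig \cite{F1} shows that a block of negative level, together with its Verma modules, is determined by its integral Weyl group and the stabilizer of its antidominant weight. So for $k$ prime to $6$, the $\la$-summand of $\mathcal O_\kappa$ is equivalent to the $k\la$-summand of $\mathcal O_{\kappa'}$, where $\kappa'=-k\ell/\mathsf m$. Weyl modules correspond, being the largest quotients of Verma modules in these subcategories.

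For large $k$, the equivalence of \cite{KL,L2} identifies the latter summand with $\Rep_{k\la}(\U_{\zeta'})$, where $\zeta'=\exp(\pi\sqrt{-1}/\mathsf m\kappa')$, and it matches the Weyl modules. Corollary \ref{characters}(i) completes the proof.
\end{proof}

\end{document}
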